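\documentclass{scrartcl}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[defi]{Example}
\newtheorem{rem}[defi]{Remark}

\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hG}{\widehat{G}}

\begin{document}

\title{Anderson Localization at Large Disorder for Block Factor Potentials in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In dimension two and higher, the known proofs of localization at large disorder for dependent potentials need additional structure, such as regular conditional distributions or an analytic dependence on independent variables with a density. We show that no such structure is needed if the potential is a bounded measurable function of finitely many neighboring iid variables. If its marginal distribution has no atoms, then at large disorder the whole spectrum is almost surely pure point, with exponentially decaying eigenfunctions. If there are atoms, this holds away from them. For potentials of finite range, this answers a question of Kr\"uger \cite{krue}.

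For general potentials of this kind, dynamical localization has been available only in dimension one (see Damanik, Gorodetski and Kleptsyn \cite{dgk}). We prove it at large disorder in every dimension, with an asymptotically optimal rate of decay. The main step shows that the effects of replacing single variables by independent copies cannot all cancel.
\end{abstract}

\section{Spectral Localization}

Random Schr\"odinger operators describe an electron in a disordered solid, and strong disorder is expected to trap the electron at all energies. We work on $\Z^d$ with $d\geq1$, write $|x|$ for the maximum norm and put $\Lambda_r(x)=\{y\in\Z^d:|y-x|\leq r\}$.

\begin{defi}
The Schr\"odinger operator on $\ell^2(\Z^d)$ with potential $(V_x)_{x\in\Z^d}$ and disorder $\lambda>0$ is
\[
(H\psi)(x)=\frac1\lambda\sum_{y\sim x}\psi(y)+V_x\psi(x),
\]
where the sum runs over the $2d$ nearest neighbors of $x$.
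\end{defi}

For iid potentials with a H\"older continuous distribution and large $\lambda$, the spectrum of $H$ is pure point. This can be shown with the multiscale analysis of Fr\"ohlich and Spencer \cite{fs} (see von Dreifus and Klein \cite{dk1}) or with the fractional moment method of Aizenman and Molchanov \cite{am}. Both methods average over the potential at one site in order to show that an eigenvalue of a finite box is rarely close to a given energy. A bound of this kind is called a Wegner estimate.

For singular distributions this averaging fails. Bourgain and Kenig \cite{bk} treated the continuum Bernoulli model by proving a Wegner estimate scale by scale. On the lattice, Bernoulli potentials near the edge of the spectrum were treated by Ding and Smart \cite{ds} for $d=2$, by Li and Zhang \cite{lz} for $d=3$ and recently by Li, Liu and Zhang \cite{llz} for all $d\geq2$. Imbrie \cite{imbr} obtained localization at large disorder for the uniform distribution on a large number of equally spaced values. In all these lattice results the potential is iid.

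For dependent potentials, the classical methods work if the conditional distribution of $V_x$ given the other values is regular, see \cite{dk2} and \cite{am}. This assumption can fail even in the most basic model of weak dependence:

\begin{defi}
A potential is called a block factor if
\[
V_x=f\left((\omega_{x+y})_{|y|\leq m}\right)
\]
for an iid field $(\omega_x)_{x\in\Z^d}$, an integer $m$ and a bounded measurable real function $f$. We use the normalization $|f|\leq1$.
\end{defi}

One variable $\omega_y$ now moves the potential at several sites, possibly in opposite directions. For linear $f$ and regular distributions, localization at large disorder was shown by Elgart, Tautenhahn and Veseli\'c \cite{etv} under a sign condition on the outermost coefficients, and by Elgart, Shamis and Sodin \cite{ess} without it. Building on a method of Bourgain \cite{bour}, Kr\"uger \cite{krue} treated analytic functions of variables with a bounded density, also of infinite range. He asked whether analyticity can be weakened to smoothness or quasi-analyticity \cite[Section 3]{krue}, and noted that it is unclear how to prove a Wegner estimate for singular distributions. For $d=1$, Damanik, Gorodetski and Kleptsyn \cite{dgk} proved localization for every nonconstant block factor at every disorder. Their proof rests on products of $2\times2$ transfer matrices.

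Our aim is to treat measurable $f$ and arbitrary $\omega_x$ in all dimensions. The following examples show what has to be covered.

\begin{exa}[Nonlinear moving averages]
Let $V_x=g(\sum_{|y|\leq m}a_y\omega_{x+y})$, where the coefficients have arbitrary signs and are not all zero, $\omega_0$ has a continuous distribution function, and $g$ is a bounded Borel function with countable level sets. Then $V_0$ has no atoms, but its distribution may be singular, and $g$ may be discontinuous.
\end{exa}

\begin{exa}[Moving range]
Let $\omega_0\in[0,1]$ have a continuous distribution function and put $V_x=\max_{\Lambda_1(x)}\omega-\min_{\Lambda_1(x)}\omega$. Again $V_0$ has no atoms. But neighboring values of $V$ coincide with positive probability, so the conditional distributions do have atoms.
\end{exa}

\begin{exa}[Exact cancellation]
Let $\omega_0$ be uniform on $[1,2]$ and $V_x=-\frac1{4d}\sum_{y\sim x}\omega_y/\omega_x$. For $\lambda=4d$, the function $\psi(x)=\omega_x$ solves $H\psi=0$ for every realization. Changing one variable changes the potential at $2d+1$ sites, but leaves this solution unchanged at all sites except one.
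\end{exa}

So the effects of one variable at different sites can cancel completely. Nevertheless, at large disorder a condition on the marginal distribution is all that is needed:

\begin{theo}\label{th1}
Let $d\geq1$, let $V$ be a block factor, let $K\subset\R$ be a compact set containing no atom of $V_0$, and let $0<\gamma<1$. Then there is a $\lambda_0$ such that for every $\lambda\geq\lambda_0$, almost surely, the spectrum of $H$ in $K$ is pure point and every eigenfunction with eigenvalue in $K$ satisfies
\[
\limsup_{|y|\to\infty}\frac{\log|\psi(y)|}{|y|}\leq-\gamma\log\lambda .
\]
In particular, if $V_0$ has no atoms, this holds for the whole spectrum.
\end{theo}

\section{Dynamical Localization}

Pure point spectrum does not by itself prevent a wave packet from spreading. This was shown by del Rio, Jitomirskaya, Last and Simon \cite{djls}, who also found a sufficient condition: the eigenfunctions should decay around their centers with constants that grow slowly with the position of the center. Germinet and De Bi\`evre \cite{gdb} derived such bounds from multiscale analysis. For block factors, dynamical localization was obtained in the linear and analytic cases mentioned above, and for $d=1$ away from finitely many energies \cite{dgk}.

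For an eigenfunction $\psi$, let $x_\psi$ be a site where $|\psi|$ is maximal.

\begin{theo}\label{th2}
Under the assumptions of Theorem \ref{th1}, there is a $\lambda_0$ such that for every $\lambda\geq\lambda_0$ the following holds almost surely. There is a $C_\omega<\infty$ such that every normalized eigenfunction with eigenvalue in $K$ satisfies
\begin{equation}\label{sule}
|\psi(y)|\leq C_\omega\,\lambda^{|x_\psi|^{2/3}-\gamma|y-x_\psi|}\qquad\text{for all }y\in\Z^d.
\end{equation}
\end{theo}

Summing over the eigenfunctions gives a bound which is uniform in time:

\begin{cor}\label{cor1}
Under the assumptions of Theorem \ref{th1} and for every sufficiently large $\lambda$, there is almost surely a $C_\omega<\infty$ with
\[
\sup_{t\in\R}\left|\left\langle\delta_y,e^{-\ii tH}\one_K(H)\delta_x\right\rangle\right|\leq C_\omega\,\lambda^{3|x|^{2/3}-\gamma|x-y|}\qquad\text{for all }x,y\in\Z^d.
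\]
If $V_0$ has no atoms, the projection $\one_K(H)$ can be omitted.
\end{cor}

\begin{rem}
No exponent $\gamma>1$ is possible. If $b_r$ is the supremum of $|\psi(x)|$ over $x_1\in\{r,r+1\}$, the eigenvalue equation gives $b_{r-1}\leq(2\lambda+4d)b_r$. So no eigenfunction decays at a rate above $\log(2\lambda+4d)$.
\end{rem}

\begin{rem}
Some condition on atoms is necessary, as constant potentials show. The threshold $\lambda_0$ depends on the joint law of $V$ and is not explicit. Our proof uses that $f$ is bounded and of finite range, and that single variables $\omega_y$ can be resampled. It does not cover Kr\"uger's question for infinite range, nor finitely dependent fields which are not block factors.
\end{rem}

\section{Auxiliary Results}

Throughout this section, $E_0$ is a point in the support of $V_0$ which is not an atom, and $E$ is an energy close to $E_0$. We write sites as $x=(x_1,v)$ with $v\in\Z^{d-1}$, and $e_1=(1,0)$. A \emph{layer} consists of the sites with a given $x_1$, and a \emph{line} of the sites with a given $v$.

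\subsection{Resampling a Single Variable}

Let $\omega'$ be an independent copy of $\omega$. Let $\omega^y$ be the field obtained by replacing $\omega_y$ with $\omega'_y$, let $V^y$ be its potential, and put
\[
U_x=V_x-E,\qquad U^y_x=V^y_x-E.
\]
As $V_0$ is not constant, the finite set of all $y$ with $\Prob[V_0^y\neq V_0]>0$ is not empty, and $V_0$ is almost surely a function of the variables in this set. We shift $\omega$ so that a point of this set with the largest first coordinate becomes the origin. After enlarging $m\geq1$, we may thus assume that $V_x$ depends only on the $\omega_y$ with $|y-x|\leq m$ and $y_1\leq x_1$, and that
\[
0\in F:=\left\{v\in\Z^{d-1}:\Prob\left[V^0_{(0,v)}\neq V_{(0,v)}\right]>0\right\}.
\]

For large $\lambda$, a solution which decays in direction $e_1$ at almost the maximal rate evolves on each line separately. If $u(v)$ is its amplitude on line $v$, the leading effect of resampling $\omega_{(j,0)}$ will turn out to be $\sum_{v\in F}h_j(v)u(v)^2$, where for $j>m$
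\[
h_j(v)=\left(U^y_x-U_x\right)\frac{U_x}{U^y_x}\prod_{i=m+1}^jU_{(i,v)}^{-2},\qquad x=(j,v),\quad y=(j,0).
\]
One such sum can vanish. We show that finitely many of them cannot vanish together, using a consequence of the Kolmogorov-Rogozin inequality.

\begin{lem}[Kolmogorov, Rogozin \cite{rogo}]\label{lemKR}
Let $Y_1,Y_2,\ldots$ be independent real random variables. Suppose that for some $\delta>0$, infinitely many of them satisfy $\sup_z\Prob[|Y_n-z|\leq\delta]\leq1-\delta$. Then $|Y_1+\dots+Y_n|\to\infty$ in probability.
\end{lem}

\begin{lem}\label{lemN}
There are integers $t$ and $j_1,\ldots,j_{|F|}\in(m,t-m)$, a constant $\eta>0$, and an event $\mathcal N$ of probability $q>0$ which depends only on $\omega,\omega'$ in the layers $1,\ldots,t$, with the following property. On $\mathcal N$, for all $E$ with $|E-E_0|\leq\eta$,
\begin{gather}
|U_x|\geq\eta,\quad|U_x^{(j_i,0)}|\geq\eta\qquad\text{for all $i$ and all }x\in[m+1,t]\times[-m,m]^{d-1},\label{nice1}\\
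\max_i\Big|\sum_{v\in F}h_{j_i}(v)u(v)^2\Big|\geq\eta\,|u(0)|^2\qquad\text{for all }u\in\C^F.\label{nice2}
\end{gather}
\end{lem}

\subsection{Bounds for the Green's Function}

We use a multiscale analysis \cite{fs,dk1} in which the Wegner estimate is part of the induction, as in \cite{bk}. Put $a=6d+10$, $p=5ad$, $J=2a$, $\sigma_0=\frac14$, $\mu_0=1-\frac\tau2$ and, for $k\geq1$,
\[
L_k=L_{k-1}^a,\qquad\sigma_k=L_k^{1/2},\qquad\mu_k=\mu_{k-1}-L_k^{-1/2}.
\]
The parameters are fixed in this order: a small $\tau\leq\min\{\frac1{20},\frac{1-\gamma}3\}$, a large integer $L_0$, a short compact interval $I\subset[-2,2]$ with $E_0$ in its interior, and a large $\lambda_0$. Lemma \ref{lemN} also applies to the reflected field $(V_{(-x_1,v)})$, and we choose the parameters to suit both fields.

From now on $E\in I$ and $\lambda\geq\lambda_0$. The constants $c,C>0$ and those in $O(\cdot)$ depend only on $d$, the field and $E_0$. We take $L_0$ so large that $\mu_k\geq1-\tau$ for all $k$, and that the finitely many polynomials in $L_k$ which occur below are at most $\lambda^{\tau L_k}$.

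A \emph{box} is a product of finite intervals of integers. For a box $R$, let $H_R$ be the restriction of $H$ to $R$ and $G_R=(H_R-E)^{-1}$. Functions on $R$ are extended by zero.

\begin{defi}\label{defgood}
A site $x$ is $0$-good if $|U_y|\geq\lambda^{-\tau/4}$ for all $y\in\Lambda_{L_0}(x)$. For $k\geq1$, it is $k$-good if the following two conditions hold.
\begin{itemize}
\item[(a)] The $(k-1)$-bad sites in $\Lambda_{L_k}(x)$ can be covered by $J$ cubes of radius $5L_{k-1}$.
\item[(b)] For every box $B$ with at least $L_k$ layers and $x\in B\subset\Lambda_{L_k-1}(x)$, the inverse $G_B$ exists and
\[
\sum_{y\in B}|G_B(x,y)|\leq\lambda^{\sigma_k},\qquad\sum_{y\in B,\ |y-x|=L_k-1}|G_B(x,y)|\leq\lambda^{-\mu_kL_k}.
\]
\end{itemize}
A site which is not $k$-good is $k$-bad.
\end{defi}

Whether $x$ is $k$-good depends only on $V$ in $\Lambda_{2L_k}(x)$. For a $0$-good site, the Neumann series gives
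\[
\sum_{|y-x|\geq n}|G_B(x,y)|\leq2\lambda^{\tau/4}\big(2d\lambda^{-1+\tau/4}\big)^n,
\]
so (b) also holds for $k=0$ if $L_0\geq8/\tau$ and $\lambda$ is large. Now let $R$ be a box with at least $L_k$ layers, let $x\in R$ be $k$-good and let $\varphi$ be any function on $R$. Applying (b) to $B=R\cap\Lambda_{L_k-1}(x)$, we get
\begin{equation}\label{apriori}
|\varphi(x)|\leq\lambda^{\sigma_k}\max_{R\cap\Lambda_{L_k}(x)}|(H_R-E)\varphi|+\tfrac12\lambda^{-\mu_kL_k}\max_{\Lambda_{L_k}(x)}|\varphi|.
\end{equation}

For the next three lemmas we fix $k\geq0$ and abbreviate
\[
\ell=L_k,\quad L=L_{k+1},\quad\mu=\mu_k,\quad s=\ell^2,\quad\rho_0=\ell^{3d+4},\quad Q=\lambda^{(18J+4)\ell}.
\]
Let $D$ be a deterministic union of at most $J$ cubes of radius $5\ell$, which will later contain the bad sites. Let $R=[r_-,r_+]\times S$ be a deterministic box of diameter at most $2L$. An imaginary potential on $D$ removes the resonances there, so we put
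\[
\hG_R=(H_R-E-\ii\one_D)^{-1}.
\]
This matrix is complex symmetric. Transposition without conjugation is denoted by ${}^T$.

\begin{lem}\label{lemabs}
If $R$ has at least $\ell$ layers and all sites of $R\setminus D$ are $k$-good, then $\hG_R$ exists and
\begin{equation}\label{abs}
|\hG_R(x,y)|\leq\lambda^{(18J+3)\ell-\mu|x-y|}\qquad\text{for all }x,y\in R.
\end{equation}
\end{lem}

By (\ref{abs}), a block of $\hG_R$ between two sets at distance $n\geq0$ has norm and absolute row sums at most $Q\lambda^{-\mu n}$.

To remove the imaginary potential again, we expose the field layer by layer. Let $R_r=\{x\in R:x_1\leq r\}$. Let $\mathcal G_r$ be the event that $\hG_{R_r}$ exists and satisfies (\ref{abs}), and that all sites of $R_{r-2\ell}\setminus D$ are $k$-good. It depends only on $\omega$ in the layers up to $r$. Let $A_r$ be the $S\times S$ block of $\hG_{R_{r+s}}$ whose rows and columns lie in layer $r+1$. The following bound takes the place of averaging over a single site.

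\begin{lem}\label{lemtrial}
Suppose that the layers $r-s,\ldots,r+s$ meet $R$ but not $D$. Fix the values of $\omega$ in the layers up to $r$, a unit vector $w\in\C^S$ and a number $\zeta\in\C$. Then the event
\[
\mathcal A=\mathcal G_r\cap\mathcal G_{r+s}\cap\left\{|w^TA_rw-\zeta|\leq\lambda^{-s/4}\right\}
\]
has conditional probability at most $1-c\ell^{-2d}$.
\end{lem}

With this bound, the resonant modes of a part of $D$ can be removed one at a time. For iid potentials, such a gradual removal was used by Imbrie \cite{imbr}, together with the fact that lattice solutions decay at most exponentially (see Craig and Simon \cite{cs}).

\begin{lem}\label{lemweg}
Let $R$ have at least $L$ layers, let $\rho_0\leq\rho\leq32^J\rho_0$, and let $D'\subset D\cap R$ be a nonempty deterministic set of diameter at most $\rho$. Write $P$ for the restriction to $D'$. Outside an event of probability at most $e^{-\ell}$, the following holds: if all sites of $R\setminus D$ are $k$-good, then $1+\ii P\hG_RP^T$ is invertible and
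\[
\big\|(1+\ii P\hG_RP^T)^{-1}\big\|\leq\lambda^{10\rho}.
\]
\end{lem}

This closes the induction over the scales:

\begin{lem}\label{lemmsa}
For all $k\geq0$, $x\in\Z^d$ and $E\in I$ we have $\Prob[x\text{ is $k$-bad}]\leq L_k^{-p}$.
\end{lem}

Finally, we need a statement for all energies at once. For related passages from fixed to variable energies, see \cite{etv} and Chulaevsky \cite{chul}. With $B=\Lambda_{L_k-1}(x)$, let $\Sigma_k(x)$ be the set of all real $E$ which are eigenvalues of $H_B$ or satisfy
\[
\sum_{|y-x|=L_k-1}G_B(x,y)^2\geq2\lambda^{-2\mu_kL_k}.
\]

\begin{lem}\label{lemtwo}
Almost surely there is a $k_0$ such that $\Sigma_k(x)\cap\Sigma_k(y)\cap I=\emptyset$ for all $k\geq k_0$ and all $x,y\in\Lambda_{2L_{k+1}^2}(0)$ with $|x-y|\geq3L_k$.
\end{lem}

\section{Proofs}

The lemmas are proved in the order in which they were stated. The two theorems and the corollary then follow from Lemma \ref{lemtwo}.

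\subsection{Auxiliary Results}

\begin{proof}[Proof of Lemma \ref{lemN}]
Let first $E=E_0$. Almost surely no $U_x$ or $U^y_x$ vanishes. Put $X_v(j)=\sum_{i=m+1}^j\log|U_{(i,v)}|$. We claim that for $v\neq v'$
\begin{equation}\label{spread}
|X_v(j)-X_{v'}(j)|\to\infty\quad\text{in probability as }j\to\infty.
\end{equation}
As in \cite{dgk}, we freeze separating layers. Let $b=2m+1$, let $\mathcal S$ be the completed $\sigma$-field generated by the $\omega_y$ with $y_1\in\{m+2,\ldots,b\}+b\Z$, and put
\[
Y_n(v)=\sum_{i=nb+1}^{(n+1)b}\log|U_{(i,v)}|.
\]
Given $\mathcal S$, the differences $Y_n(v)-Y_n(v')$, $n\geq0$, are independent.

Suppose that $Y_0(v)-Y_0(v')$ is $\mathcal S$-measurable. Adding translates of it, we see that $Y_0(0)-Y_0(b(v'-v))$ is $\mathcal S$-measurable too. These two terms depend on disjoint sets of variables, so they are independent given $\mathcal S$, and hence $Y_0(0)$ itself is $\mathcal S$-measurable. But
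\[
e^{Y_0(0)}\leq2^b\,|V_{(m+1,0)}-E_0|.
\]
The right side is independent of $\mathcal S$, and its essential infimum is $0$ because $E_0$ lies in the support. So $e^{Y_0(0)}=0$ almost surely, which is impossible as $E_0$ is not an atom.

Thus the conditional law of $Y_n(v)-Y_n(v')$ is nondegenerate with positive probability. For even $n$ these random laws are iid, so the assumption of Lemma \ref{lemKR} holds almost surely, conditionally on $\mathcal S$. Since $X_v(j)$ differs from $\sum_{0\leq n<\lfloor j/b\rfloor}Y_n(v)$ by a tight sequence, (\ref{spread}) follows.

Next we choose $j_1<\dots<j_{|F|}$ such that $h_{j_1},\ldots,h_{j_{|F|}}\in\R^F$ are linearly independent with positive probability. Suppose that $0\leq i<|F|$ and that the first $i$ vectors are linearly independent on an event $\mathcal D$ of positive probability. Choose a vector $z\neq0$ orthogonal to them, as a measurable function of these vectors, and a $v^*\in F$ with $\Prob[\mathcal D\cap\{z(v^*)\neq0\}]>0$. For large $j$, the event $\{h_j(v^*)\neq0\}$ is independent of $\mathcal D$ and $z$, and its probability is positive and does not depend on $j$.

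Each nonzero term of $\sum_vz(v)h_j(v)$ has logarithmic modulus $-2X_v(j)$, up to a tight error. By (\ref{spread}), with probability tending to one, the moduli of any two nonzero terms differ by a factor larger than $|F|$. So for some large $j=j_{i+1}$, the sum is nonzero on a subset of $\mathcal D$ of positive probability. There $h_j$ is not in the span of the first $i$ vectors.

Put $t=j_{|F|}+m+1$. For small $\eta'>0$, it has positive probability that $\det(h_{j_i}(v))$ and all quantities in (\ref{nice1}) have modulus at least $2\eta'$. Let $\mathcal N$ be this event. By uniform continuity, the same bounds hold on $\mathcal N$ with $\eta'$ for all $E$ in a deterministic neighborhood of $E_0$. The inverse of the matrix $(h_{j_i}(v))$ is then uniformly bounded, which gives (\ref{nice2}) for small $\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemabs}]
Fix $y\in R$ and let $(H_R-E-\ii\one_D)\varphi=g\delta_y$ with $g\in\C$. On the $4\ell$-neighborhood of each cube of $D$, the values of $|x-y|$ lie in an interval of length $18\ell$. Let $\theta(x)$ be the length of the part of $[0,|x-y|]$ outside these intervals. Then $\theta$ is $1$-Lipschitz, it is constant on each of these neighborhoods, $\theta(y)=0$ and $\theta(x)\geq|x-y|-18J\ell$.

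Put $\Phi=\lambda^{\mu\theta}|\varphi|$ and $\Phi^*=\max\Phi$. It suffices to show $\Phi^*\leq\lambda^{3\ell}|g|$, since $g=0$ then gives invertibility and $g=1$ gives (\ref{abs}). Assume that $\Phi^*>\lambda^{3\ell}|g|$, and note that $\sigma_k\leq\ell/10$.

If $\dist(x,D)>\ell$, then (\ref{apriori}) gives
\[
\Phi(x)\leq\lambda^{\sigma_k+\ell}|g|+\tfrac12\Phi^*<\Phi^*.
\]
If in addition $\dist(x,D)\leq3\ell$, then $\theta$ is constant on $\Lambda_\ell(x)$. The second term gains a factor $\lambda^{-\mu\ell}$, and so $\Phi(x)\leq\lambda^{-\ell/2}\Phi^*$.

Multiply the equation by $\lambda^{2\mu\theta}\overline\varphi$, sum over the $x\in R$ with $\dist(x,D)\leq2\ell$ and take imaginary parts. The edges inside this set do not contribute, and the last bound applies at both ends of the edges leaving it. Hence
\[
\sum_{x\in D\cap R}\Phi(x)^2\leq|g|\Phi^*+2d|R|\lambda^{-\ell}(\Phi^*)^2\leq\lambda^{-\ell/2}(\Phi^*)^2 .
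\]
For the remaining sites, which satisfy $0<\dist(x,D)\leq\ell$, inequality (\ref{apriori}) now gives
\[
\Phi(x)\leq\lambda^{\sigma_k}\left(\lambda^\ell|g|+\lambda^{-\ell/4}\Phi^*\right)+\tfrac12\lambda^{-\mu\ell}\Phi^*<\Phi^*.
\]
So $\Phi<\Phi^*$ everywhere, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemtrial}]
We may assume that $r=0$ and that $\mathcal G_0$ holds. All probabilities are conditional on the fixed layers. We will construct a deterministic set $Y$ of at most $Cs^d$ sites in positive layers, and an event $\mathcal B$ depending on $(\omega,\omega')$ with $\Prob[\mathcal B]\geq\frac12$, such that almost surely
\begin{equation}\label{goal}
\omega\in\mathcal A\text{ and }(\omega,\omega')\in\mathcal B\quad\Longrightarrow\quad\omega^y\notin\mathcal A\text{ for some }y\in Y.
\end{equation}
Since $\omega^y$ has the same law as $\omega$, this implies $\frac12\leq(|Y|+1)\Prob[\mathcal A^c]$, which is the assertion.

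Let $\omega\in\mathcal A$. Write $G=\hG_{R_s}$, regard $w$ as a function on layer $1$, and put
\[
\varphi=Gw,\qquad\xi(x)=(-\lambda)^{x_1}\varphi(x).
\]
By (\ref{abs}), we have $|\xi|\leq Q^2\lambda^{\tau s}$ in the layers $1,\ldots,s$. For $x\in R$ with $2\leq x_1\leq s$, the equation for $\varphi$ reads
\begin{equation}\label{rec}
\xi(x-e_1)=U_x\xi(x)+\lambda^{-1}\sum_{x'\sim x,\ x'_1=x_1}\xi(x')-\lambda^{-2}\xi(x+e_1).
\end{equation}

\emph{Step 1: A starting point.} Let $v_0$ maximize $|w|$, so that $|w(v_0)|\geq\lambda^{-\ell}$, and let $Z=\{1,2\}\times\{v:|v-v_0|\leq s\}$. On $R_0$, the function $\varphi$ is obtained by placing $-\lambda^{-1}\varphi(1,\cdot)$ on layer $0$ and applying $\hG_{R_0}$. As $\|\varphi\|\leq Q$, it follows that
\[
|\varphi(0,v_0)|\leq Q\max_Z|\varphi|+Q^2\lambda^{-s/2}.
\]
The equation at $(1,v_0)$ therefore gives $\lambda^{-\ell}\leq2Q\max_Z|\varphi|+Q^2\lambda^{-s/2}$. So there is a $z_0\in Z$ with $|\xi(z_0)|\geq Q^{-2}$.

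\emph{Step 2: A path with few jumps.} Let $W=[0,t+1]\times[-t,t]^{d-1}$. Call $z$ \emph{calm} if $|\xi|\leq\lambda^{1/8}|\xi(z)|$ on $z+W$. For calm $z$ with $1\leq z_1\leq s/2$, (\ref{rec}) gives
\begin{equation}\label{line}
\xi(x-e_1)=U_x\xi(x)+O(\lambda^{-7/8})|\xi(z)|\qquad\text{for }x\in z+[1,t]\times[-m,m]^{d-1}.
\end{equation}
On lines outside $R$ this is trivially true. Since $|U_x|\leq3$, we get for large $\lambda$
\begin{equation}\label{lower}
|\xi(z+je_1)|\geq4^{-j}|\xi(z)|\qquad\text{for }0\leq j\leq t.
\end{equation}

Starting at $z_0$, make $N=\lfloor s/(40t)\rfloor$ steps as follows. From a calm site $z$, make a \emph{straight step} to $z+te_1$. From any other site $z$, \emph{jump} to a site of $z+W$ where $|\xi|>\lambda^{1/8}|\xi(z)|$. The path stays in $R$, in the layers from $1$ to $2+s/20$. For large $L_0$ and $\lambda$ we have $Q^44^s\leq\lambda^{\tau s}$. So (\ref{lower}) shows that
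\begin{equation}\label{size}
|\xi(z)|\geq Q^{-2}4^{-s}\geq\lambda^{-\tau s}\qquad\text{along the path.}
\end{equation}
If the path has $n$ jumps, then $Q^{-2}4^{-s}\lambda^{n/8}\leq Q^2\lambda^{\tau s}$. Hence $n\leq16\tau s\leq\varepsilon N$, where $\varepsilon=1280\,t\tau$.

\emph{Step 3: The event $\mathcal B$.} Call $z$ \emph{nice} if the translate of $\mathcal N$ by $z$ occurs. Consider all paths which start in $Z$ and have $N$ steps in $W$, where at most $\varepsilon N$ steps are marked as jumps and the others are straight. Their number is at most
\[
|Z|\,(e|W|/\varepsilon)^{\varepsilon N}\leq e^{qN/32},
\]
if $\tau$ is small and $L_0$ is large. We may assume $\varepsilon\leq\frac12$.

Let $\mathcal B$ be the event that on each of these paths at least $qN/4$ straight steps start at nice sites. On a fixed path the first coordinate never decreases. So for different straight steps, niceness of the starting point depends on disjoint sets of positive layers. By Chernoff's inequality, a fixed path fails with probability at most $e^{-qN/16}$. Thus $\Prob[\mathcal B]\geq\frac12$.

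\emph{Step 4: Avoiding the bad sites of smaller scales.} Call $z$ \emph{clean} if for every $j<k$ the cube $\Lambda_{5\sigma_{j+1}}(z)$ contains no $j$-bad site. If a site of the path from Step 2 is not clean, its \emph{type} is the largest $j$ for which this fails. By $\mathcal G_s$, all sites of the path are $k$-good. Hence a site of type $j$ is $(j+1)$-good.

Cut the path into at most $CN/L_{j+1}$ pieces of diameter at most $L_{j+1}/2$. This is possible since $L_{j+1}\leq\ell\leq N$. If a piece contains a site of type $j$, apply Definition \ref{defgood}(a) at this site. It shows that all sites of type $j$ in the piece lie in at most $J(10\sigma_{j+1}+10L_j+1)$ layers. Different straight steps start in different layers. So the number of straight steps which start at a site that is not clean is at most
\[
CN\sum_{j\geq1}L_j^{-1/2}<qN/4.
\]
On $\mathcal B$, the path therefore contains a site $z$ which is calm, nice and clean. We fix such a $z$.

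\emph{Step 5: The Green's function near $z$.} Fix $x'\in(z+W)\cap R$ and put $b(n)=\max_{\Lambda_n(z)}|G(\cdot,x')|$. The cube $\Lambda_{s/2}(z)$ does not meet $D$, and all its sites in $R$ are $k$-good. Suppose that $j\leq k$, that $n\leq s/2$ and that all sites of $R\cap\Lambda_n(z)$ are $j$-good. Then iteration of (\ref{apriori}) gives, for $iL_j\leq n$,
\[
b(n-iL_j)\leq2\lambda^{\sigma_j}+\lambda^{-iL_j/2}\,b(n).
\]
With $j=k$, $n=\lfloor s/2\rfloor$, $i=\lfloor\ell/4\rfloor$ and $b(n)\leq Q$, we get $b(s/5)\leq3\lambda^{\sigma_k}$. For $j<k$, cleanness allows $n=5\sigma_{j+1}$ and $iL_j=3\sigma_{j+1}$. So $b(5\sigma_{j+1})\leq3\lambda^{\sigma_{j+1}}$ implies $b(2\sigma_{j+1})\leq3\lambda^{\sigma_j}$. Descending to $j=0$, we obtain
\begin{equation}\label{tame}
|G(x,x')|\leq3\lambda^{1/4}\qquad\text{for }x,x'\in(z+W)\cap R.
\end{equation}

\emph{Step 6: Resampling.} Put $u(v)=\xi(z+(m,v))$, and let $h_j$ now denote the vectors translated by $z$. By (\ref{nice2}) and (\ref{lower}), there is a $j\in\{j_1,\ldots,j_{|F|}\}$ with
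\begin{equation}\label{nondeg}
\Big|\sum_{v\in F}h_j(v)u(v)^2\Big|\geq c\,|\xi(z)|^2.
\end{equation}
Let $y=z+je_1$. This site lies in $Y=[1,s]\times\{v:|v-v_0|\leq2s\}$.

Assume that $\omega^y\in\mathcal A$, and let $\varphi^y$ and $A_0^y$ be the objects belonging to $\omega^y$. Within $R$, the difference $U^y-U$ is supported in
\[
X=\left(y+[0,m]\times[-m,m]^{d-1}\right)\cap R.
\]
The equation for $G(\cdot,x')$, together with (\ref{nice1}) and (\ref{tame}), gives $G(x,x')=\delta_{xx'}/U_x+O(\lambda^{-3/4})$ for $x,x'\in X$. We insert this into the resolvent identity $\varphi=\varphi^y+G(U^y-U)\varphi^y$ and obtain
\[
\varphi^y(x)=\frac{U_x}{U^y_x}\varphi(x)+O(\lambda^{-3/4})\max_X|\varphi|\qquad\text{for }x\in X.
\]
Since $z$ is calm, $|\varphi(x)|\leq\lambda^{-x_1+1/8}|\xi(z)|$ on $X$. In layer $y_1$, the difference $U^y-U$ almost surely vanishes except at the sites $z+(j,v)$ with $v\in F$. There (\ref{line}) and (\ref{nice1}) give
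\[
\xi(z+(j,v))=u(v)\prod_{i=m+1}^jU_{z+(i,v)}^{-1}+O(\lambda^{-7/8})|\xi(z)|.
\]
In the later layers of $X$, the bound for $|\varphi|^2$ is smaller by a factor $\lambda^{-2}$. Using the resolvent identity and the symmetry of $G$, we arrive at
\begin{align*}
w^T(A_0-A^y_0)w&=\sum_{x\in X}\varphi(x)\left(U^y_x-U_x\right)\varphi^y(x)\\
&=\lambda^{-2y_1}\Big(\sum_{v\in F}h_j(v)u(v)^2+O(\lambda^{-1/2})|\xi(z)|^2\Big).
\end{align*}
By (\ref{nondeg}), (\ref{size}) and $y_1\leq s/20+t+2$, the modulus of this number is at least $c\lambda^{-s/5-2t-4}>2\lambda^{-s/4}$. So $\omega$ and $\omega^y$ cannot both lie in $\mathcal A$. This proves (\ref{goal}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemweg}]
Let $r_0$ be the last layer which meets $D'$. On at least one side of $D'$, the box $R$ has $\rho_0+2$ further layers. The assertion concerns only $V$, and Definition \ref{defgood} is invariant under reflection. Passing to the reflected field if necessary, we may assume $r_+\geq r_0+\rho_0+2$. If all sites of $R\setminus D$ are $k$-good, then Lemma \ref{lemabs} shows that $\mathcal G_r$ holds for $r_0+s\leq r\leq r_+$.

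\emph{Step 1: A recursion.} Let $\beta=\ii(1-\lambda^{-L})$. On $\mathcal G_r$, let $K_r$ be the block of $\hG_{R_r}$ with rows in layer $r$ and columns in $D'$, and put
\[
M_r=1+\beta P\hG_{R_r}P^T,\qquad\Gamma_r=K_rM_r^{-1}K_r^T.
\]
Here $M_r$ is invertible because $H_{R_r}-E-\ii\one_D+\beta\one_{D'}$ is. Indeed, by taking imaginary parts we see that a vector in the kernel of the latter vanishes on $D$, so it lies in the kernel of $H_{R_r}-E-\ii\one_D$.

Let $r<r'$ and assume $\mathcal G_r\cap\mathcal G_{r'}$. Let $\iota$ place a vector of $\C^S$ on layer $r+1$. The resolvent identity gives
\begin{equation}\label{res}
\hG_{R_{r'}}P^T=\hG_{R_r}P^T-\lambda^{-1}\hG_{R_{r'}}\iota K_r,
\end{equation}
where the first term on the right vanishes beyond layer $r$. Restricting (\ref{res}) to layer $r'$, to layer $r+1$ and to $D'$, and using symmetry, we get
\[
K_{r'}=TK_r,\qquad M_{r'}=M_r+K_r^T\Theta K_r.
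\]
Here $\Theta=\beta\lambda^{-2}\iota^T\hG_{R_{r'}}\iota$ has norm at most $Q$, and $T$ is the restriction of $-\lambda^{-1}\hG_{R_{r'}}\iota$ to layer $r'$. With $\Xi=K_rM_{r'}^{-1}K_r^T$, it follows that
\begin{equation}\label{ricc}
\Gamma_{r'}=T\,\Xi\,T^T,\qquad\Xi=\Gamma_r-\Gamma_r\Theta\,\Xi.
\end{equation}

\emph{Step 2: Counting resonant modes.} Let $\nu_r$ be the number of singular values of $\Gamma_r$ above $\lambda^{-s/2}$. Then $\nu_r\leq|D'|\leq C\ell^d$. Since $\Gamma_r$ is complex symmetric, it has a Takagi factorization $\Gamma_r=\sum_j\kappa_jw_jw_j^T$, with orthonormal $w_j$ and singular values $\kappa_1\geq\kappa_2\geq\dots$.

Take $r'=r+s$. Then $\|T\|\leq\lambda^{-s/2}$ and $\Theta=\beta\lambda^{-2}A_r$. By (\ref{ricc}), the matrix $\Xi$ has at least $\nu_{r'}$ singular values above $\lambda^{s/2}$. So there is a subspace $\mathcal V$ of dimension $\nu_{r'}$ whose elements can be written as $u=\Xi\tilde u$, with $\tilde u$ linear in $u$ and $\|\tilde u\|\leq\lambda^{-s/2}\|u\|$. By (\ref{ricc}), we have $u=\Gamma_r(\tilde u-\Theta u)$. Hence
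\[
\Big\|u-\sum_{j\leq\nu_r}\alpha_jw_j\Big\|\leq2Q\lambda^{-s/2}\|u\|\leq\tfrac12\|u\|,\qquad\text{where }\alpha_j=\kappa_jw_j^T(\tilde u-\Theta u).
\]
The linear map $u\mapsto(\alpha_j)_{j\leq\nu_r}$ is therefore injective on $\mathcal V$, and $\nu_{r+s}\leq\nu_r$.

If $\nu_{r+s}=\nu_r\geq1$, this map is onto. So some $u$ has $\alpha=(1,0,\ldots,0)$, and then $\|u\|\leq2$ and $\|u-w_1\|\leq4Q\lambda^{-s/2}$. The equation $\alpha_1=1$ gives
\[
|\kappa_1^{-1}+w_1^T\Theta w_1|\leq6Q^2\lambda^{-s/2}.
\]
Thus $|w_1^TA_rw_1-\zeta|\leq\lambda^{-s/4}$ with $\zeta=-\lambda^2/(\beta\kappa_1)$. Both $w_1$ and $\zeta$ are determined by the layers up to $r$. If the layers $r-s,\ldots,r+s$ do not meet $D$, Lemma \ref{lemtrial} shows that, given the layers up to $r$, the event
\begin{equation}\label{fail}
\mathcal G_r\cap\mathcal G_{r+s}\cap\{\nu_{r+s}=\nu_r\geq1\}
\end{equation}
has probability at most $1-c\ell^{-2d}$.

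Consider $r=r_0+ns$ for $1\leq n<\ell^{3d+2}$. All but at most $4J$ of these values satisfy the condition on $D$. Call such a value a success if (\ref{fail}) does not occur. This is decided by the layers up to $r+s$. So the number of successes stochastically dominates a binomial variable with mean at least $c\ell^{d+2}$, and by Chernoff's inequality it exceeds $|D'|$ with probability at least $1-e^{-\ell}$. If all $\mathcal G_r$ hold, every success with $\nu_r\geq1$ decreases $\nu_r$. Outside the exceptional event we therefore have $\nu_r=0$ for $r=r_0+\rho_0$.

\emph{Step 3: Back to $D'$.} Take this $r$ and $r'=r_+$. Then $\|\Gamma_r\|\leq\lambda^{-s/2}$, and (\ref{ricc}) gives $\|\Xi\|\leq2\lambda^{-s/2}$. Let
\[
\widetilde G=(H_R-E-\ii\one_D+\beta\one_{D'})^{-1}=\hG_R-\beta\,\hG_RP^TM_{r_+}^{-1}P\hG_R.
\]
By (\ref{res}), we have $|\widetilde G(x,y)|\leq Q+Q^2\|\Xi\|\leq2Q$ for $x,y$ in the layers $r+1$ and $r+2$.

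If a column of $\widetilde G$ is bounded by $b\geq1$ on two consecutive layers, its equation bounds it by $\lambda(1+4b)+2db\leq\lambda^2b$ on the preceding layer. The same holds for rows. At most $2\rho+1$ such steps in each variable give $|\widetilde G(x,y)|\leq2Q\lambda^{8\rho+4}$ for $x,y\in D'$. So $M_{r_+}^{-1}=1-\beta P\widetilde GP^T$ has norm at most $\lambda^{9\rho}$. Finally, $1+\ii P\hG_RP^T$ differs from $M_{r_+}$ by at most $Q\lambda^{-L}\leq\frac12\lambda^{-9\rho}$ in norm, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemmsa}]
For $k=0$, the probability is at most
\[
(2L_0+1)^d\,\Prob\left[|V_0-E_0|\leq|I|+\lambda^{-\tau/4}\right].
\]
As $E_0$ is not an atom, this is at most $L_0^{-p}$ for short $I$ and large $\lambda_0$.

Assume the bound for $k$, and fix $x$. For sites at mutual distances above $5\ell$, the events of being $k$-bad are independent. The probability that $\Lambda_L(x)$ contains $J+1$ such bad sites is at most
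\[
\left((3L)^d\ell^{-p}\right)^{J+1}=\left(3^dL^{-4d}\right)^{2a+1}\leq\tfrac12L^{-p}.
\]
Otherwise the $k$-bad sites of $\Lambda_L(x)$ lie in a union $D$ of at most $J$ cubes of radius $5\ell$ with centers in $\Lambda_L(x)$. Then condition (a) holds.

Group the cubes of any such $D$ into clusters as follows. Start with the single cubes and $\rho=\rho_0$. As long as two clusters are at distance at most $30\rho$, merge them and replace $\rho$ by $32\rho$. In the end $\rho\leq32^J\rho_0$, and the clusters have diameter at most $\rho$ and mutual distances above $30\rho$.

The number of choices for $D$, for a cluster and for a box $B$ as in condition (b) is polynomial in $L$. So outside an event of probability at most $\frac12L^{-p}$, the conclusion of Lemma \ref{lemweg} holds for all these choices, with $R=B$ and with $D'$ the intersection of the cluster with $B$. It remains to deduce (b).

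Take a set $D$ which covers the bad sites, and fix $B$. Let $D_1,D_2,\ldots$ be the nonempty intersections of the clusters with $B$, and let $(H_B-E)\varphi=g\delta_x$ with $g\in\C$. Then
\begin{equation}\label{repr}
\varphi=g\,\hG_B\delta_x-\ii\,\hG_B\one_D\varphi.
\end{equation}
Put $b_i=\max_{D_i}|\varphi|$ for $i\geq1$, and $D_0=\{x\}$, $b_0=|g|$. Restrict (\ref{repr}) to $D_i$ and solve for $\varphi$ on $D_i$. Lemmas \ref{lemabs} and \ref{lemweg} give
\[
b_i\leq\max_{j\geq0,\ j\neq i}\lambda^{11\rho-\mu\dist(D_i,D_j)}\,b_j\qquad(i\geq1).
\]
For $j\geq1$ the factor in front of $b_j$ is less than one. Start from an index with $b_i>0$ and pass repeatedly to a maximizing $j$. No index is repeated, so we reach $j=0$ in at most $J$ steps. Hence $b_i\leq\lambda^{12J\rho-\mu\dist(D_i,x)}|g|$, and (\ref{repr}) yields
\[
|\varphi(y)|\leq\lambda^{(12J+2)\rho-\mu|x-y|}|g|\leq\lambda^{\sigma_{k+1}/2-\mu|x-y|}|g|,
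\]
because $\sigma_{k+1}=\ell\rho_0$. The case $g=0$ shows that $G_B$ exists. The case $g=1$ gives both bounds in (b), since $\mu_{k+1}L=\mu L-\sigma_{k+1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemtwo}]
The set $\Sigma_k(x)$ is closed. Its boundary points are eigenvalues of $H_B$ or roots of a polynomial of degree $2|B|$, so there are at most $3|B|$ of them. If $E\in\Sigma_k(x)$, then $x$ is $k$-bad at energy $E$. By Lemma \ref{lemmsa}, $\Prob[E\in\Sigma_k(x)]\leq L_k^{-p}$ for every $E\in I$.

For $|x-y|\geq3L_k$, the sets $\Sigma_k(x)$ and $\Sigma_k(y)$ are independent. If they meet in $I$, their smallest common point in $I$ is either the left end of $I$ or a boundary point of one of them. Conditioning on each set in turn, we get
\[
\Prob[\Sigma_k(x)\cap\Sigma_k(y)\cap I\neq\emptyset]\leq(6|B|+1)L_k^{-p}\leq CL_k^{d-5ad}.
\]
There are at most $CL_k^{4ad}$ pairs $x,y$ to consider, so the Borel-Cantelli lemma applies.
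\end{proof}

\subsection{Spectral Localization}

\begin{proof}[Proof of Theorem \ref{th1}]
The intersection of $K$ with the support of $V_0$ is compact, so it is covered by the interiors of finitely many intervals $I$ from Section 3. Almost surely, the spectrum of $H$ lies within distance $2d/\lambda$ of the support. For large $\lambda$ these intervals therefore cover the spectrum in $K$, and it suffices to treat one of them. We fix a realization for which Lemma \ref{lemtwo} holds.

Let $E\in I$ and let $\psi$ be any solution of $H\psi=E\psi$. If $E\notin\Sigma_k(y)$, we express $\psi(y)$ through the Green's function of $\Lambda_{L_k-1}(y)$ and use the Cauchy-Schwarz inequality. This gives
\begin{equation}\label{step}
|\psi(y)|\leq\lambda^{-(1-2\tau)L_k}\max_{\Lambda_{L_k}(y)}|\psi|.
\end{equation}
Now suppose that $k\geq k_0$, $|x|\leq L_{k+1}^2$, $E\in\Sigma_k(x)$ and $L_k^{5/4}\leq|y-x|\leq L_{k+1}^{5/4}$. By Lemma \ref{lemtwo}, we can iterate (\ref{step}) $\lfloor|y-x|/L_k\rfloor-3$ times, starting from $y$. As $4L_k\leq\tau|y-x|$, we obtain
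\begin{equation}\label{decay}
|\psi(y)|\leq\lambda^{-(1-3\tau)|y-x|}\max_{\Lambda_{2|y-x|}(x)}|\psi|.
\end{equation}

By the theorem of Shnol and Berezanskii (see Kirsch \cite[Section 7]{kirs}), the spectral measures of $H$ are carried by the energies $E$ for which $H\psi=E\psi$ has a polynomially bounded solution $\psi\neq0$. Take such a solution with $E\in I$, and a site with $\psi(x)\neq0$. Then (\ref{step}) fails at $x$ for all large $k$, so $E\in\Sigma_k(x)$ for these $k$. Hence (\ref{decay}) holds for all $y$ far from $x$. Since $1-3\tau\geq\gamma$, the solution decays at the stated rate, and $E$ is an eigenvalue. There are only countably many eigenvalues, so the spectrum in $I$ is pure point.

If $V_0$ has no atoms, we take $K=[-2,2]$, which contains the spectrum for $\lambda\geq2d$.
\end{proof}

\subsection{Dynamical Localization}

\begin{proof}[Proof of Theorem \ref{th2}]
Again it suffices to treat eigenvalues $E$ in one interval $I$. At the maximum $x_\psi$, inequality (\ref{step}) fails for every $k$, so $E\in\Sigma_k(x_\psi)$ for every $k$. Let $k_1$ be the smallest $k\geq k_0$ with $|x_\psi|\leq L_{k+1}^2$. By (\ref{decay}), we have $|\psi(y)|\leq\lambda^{-\gamma|y-x_\psi|}$ whenever $|y-x_\psi|\geq L_{k_1}^{5/4}$. By the minimality of $k_1$,
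\[
L_{k_1}^{5/4}\leq L_{k_0}^{5/4}+|x_\psi|^{2/3}.
\]
For the other sites we use $|\psi(y)|\leq1$. So (\ref{sule}) holds with $C_\omega=\lambda^{L_{k_0}^{5/4}}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
We follow \cite{djls}. Apply Theorem \ref{th2} with some $\gamma'\in(\gamma,1)$ to an orthonormal basis of eigenfunctions of the range of $\one_K(H)$. For large $n$, every basis element with $|x_\psi|\leq n$ has at least half of its squared norm in $\Lambda_{2n}(0)$. By Bessel's inequality, there are at most $2(4n+1)^d$ such elements. Furthermore, (\ref{sule}) gives
\[
|\psi(x)\psi(y)|\leq C_\omega^2\,\lambda^{2|x|^{2/3}-\gamma|x-y|}\,\lambda^{2|x-x_\psi|^{2/3}-(\gamma'-\gamma)|x-x_\psi|}.
\]
The sum of the last factor over the basis is at most a random constant times $(1+|x|)^d$, and hence at most a random constant times $\lambda^{|x|^{2/3}}$. The matrix element in the corollary is bounded by $\sum_\psi|\psi(x)\psi(y)|$ at all times, which completes the proof.
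\end{proof}

\end{document}
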